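\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Hb}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\epsilon}
\newcommand{\Ho}{\mathring\nabla^2}
\newcommand{\norm}[1]{\lVert#1\rVert}
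\newcommand{\br}[1]{\langle#1\rangle}

\begin{document}

\title{Bach-flat Metrics on Products of Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C25 (primary); 53C18, 58E11, 58J55 (secondary)}
\keywords{Bach-flat metrics; Weyl energy; Bifurcation theory; Hyperbolic surfaces}

\begin{abstract}
We study the critical points of the Weyl energy on products of two closed hyperbolic surfaces. We prove that infinitely many such products carry Bach-flat metrics which are nowhere half conformally flat and are not conformally Einstein on any open set. This answers, in the negative, the question whether every compact Bach-flat four-manifold belongs to one of these two classes. The metrics branch off the product Einstein metric by the mechanism that produces Abrikosov vortex lattices, with a holomorphic quadratic differential in the role of the order parameter. We also determine the leading behaviour of the metrics and of their energies.
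\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

We consider the Bach equation for a Riemannian metric $g$ on a closed oriented four-manifold $M$:
\begin{equation}\label{B}\tag{B}
\nabla^k\nabla^lW_{ikjl}+\tfrac12\Ric^{kl}W_{ikjl}=0 .
\end{equation}
Here $W=W^++W^-$ is the Weyl tensor of $g$. Solutions of \eqref{B} are called \emph{Bach-flat}. They are the critical points of the Weyl energy \cite{Bach}
\begin{equation}\label{1.1}
\cW(g)=\int_M|W|^2\,dv_g,\qquad |W|^2=W_{ijkl}W^{ijkl}.
\end{equation}
Both \eqref{B} and \eqref{1.1} are invariant under diffeomorphisms and under conformal changes of $g$. In physics, \eqref{B} is the field equation of conformal gravity.

Two classes of solutions are classical \cite[Chap.~4]{Besse}. The first consists of the \emph{half conformally flat} metrics, for which $W^+=0$ or $W^-=0$. They minimize $\cW$, and they exist on many compact manifolds \cite{Taubes}. The second consists of the metrics which are \emph{locally conformally Einstein}, at least on a dense open set. A long-standing question, which goes back to the discussion of \eqref{1.1} in \cite{Besse}, is whether a compact four-manifold can carry a solution of any other kind.

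Without compactness such solutions exist. Abbena, Garbiero and Salamon found left-invariant ones on solvable Lie groups \cite{AGS}. In the compact case, Bach-flat K\"ahler metrics always belong to one of the two classes \cite{Der,LeBrun}. Gursky and Viaclovsky proved that Einstein metrics satisfying a spectral condition are isolated among the solutions of \eqref{B} \cite{GV1}. They also constructed critical metrics of the modified functionals $\cW+t\int R^2$, where $R$ is the scalar curvature, by gluing \cite{GV2}. We know of no earlier compact solution of \eqref{B} outside the two classes.

In this paper we construct such solutions. We use the scheme by which Ercolani, Sigal and Zhang \cite{ESZ}, following \cite{CERS}, obtained vortex lattices on hyperbolic surfaces. There, a Weitzenb\"ock formula identifies the lowest modes of the linearized Ginzburg--Landau equations with holomorphic sections. These modes condense when the curvature passes a threshold, and a quartic quantity, the Abrikosov function, decides on which side of the threshold this happens. For \eqref{B}, the constant curvature solution is replaced by the product of two hyperbolic metrics. The lowest modes are holomorphic quadratic differentials on the first factor, multiplied by Laplace eigenfunctions on the second. The threshold is reached when the eigenvalue equals $2/3$.

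\subsection{Main Results}\label{sec:1.1}

\begin{theorem}[Existence]\label{thm1.1}
For infinitely many $p$, the product of closed oriented surfaces of genera $2$ and $p$ carries a real-analytic Bach-flat metric $g$ such that
\begin{enumerate}
\item[(a)] neither $W^+$ nor $W^-$ vanishes at any point;
\item[(b)] $g$ is not conformal to an Einstein metric on any non-empty open set.
\end{enumerate}
Moreover, $\norm{g-g_0}_{C^7}\to0$ as $p\to\infty$, where $g_0$ is a product of metrics of curvature $-1$.
\end{theorem}

To describe the metrics we need some notation. For even $r\ge6$, let $\Om_r$ be the regular right-angled $r$-gon in the hyperbolic plane $\Hb$, and let $D_r$ be its symmetry group. Let
\[
\lambda_1(r)\le\lambda_2(r)\le\dots
\]
be the Dirichlet eigenvalues of $-\Delta$ on the $D_r$-invariant functions on $\Om_r$. Four copies of $\Om_r$ form a closed surface $(\Si_r,g_2)$ of genus $(r-2)/2$, to which the eigenfunctions extend by odd reflection. In Section~\ref{sec:2.1} we also fix a hyperbolic surface $(\Si,g_1)$ of genus $2$, and on it the real part $Q$ of a holomorphic quadratic differential, with $\int_\Si|Q|^2=1$. We put
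\[
M_r=\Si\times\Si_r,\qquad g_0=g_1+g_2 .
\]
We call $r$ \emph{admissible} if one of the eigenvalues $\lambda=\lambda_j(r)$ satisfies
\begin{equation}\label{1.2}
0<\lambda-\tfrac23\le r^{-1/2}.
\end{equation}
In that case, $u$ denotes a corresponding eigenfunction with $\int_{\Si_r}u^2=1$, and
\begin{equation}\label{1.3}
\xi:=2uQ,\qquad \eps:=\lambda(\lambda-\tfrac23).
\end{equation}
The counterpart of the Abrikosov function is a number $\beta(r)$, defined by the variational formula \eqref{4.4} below. Throughout the paper, $c$, $C$ and the constants in $O(\cdot)$ are independent of $r$.

Theorem~\ref{thm1.1} is a consequence of the next result.

\begin{theorem}[Parametrization and asymptotics]\label{thm1.2}
There are infinitely many admissible $r$. For every sufficiently large admissible $r$ we have
\begin{equation}\label{1.4}
\beta(r)\ge c\,(\log r)^{-2},
\end{equation}
and \eqref{B} has a real-analytic solution on $M_r$ of the form
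\begin{align}
g&=g_0+s\xi+O_{H^{10}}(s^2\log r),\label{1.5}\\
s^2&=\frac{\eps}{2\beta(r)}\Big(1+O\big(r^{-1/2}(\log r)^8\big)\Big).\label{1.6}
\end{align}
This solution has the properties (a) and (b) of Theorem~\ref{thm1.1}.
\end{theorem}

The product metric has energy $\cW(g_0)=\frac{64}3\pi^2\chi(M_r)$. The new solution lies slightly higher.

\begin{corollary}\label{cor1.3}
The solution \eqref{1.5} satisfies
\begin{equation}\label{1.7}
\cW(g)=\cW(g_0)+\frac{\eps^2}{2\beta(r)}\,(1+o(1))\qquad(r\to\infty).
\end{equation}
For every $N$, some product of two closed surfaces carries $N$ Bach-flat metrics which satisfy (a) and (b) and have pairwise different Weyl energies.
\end{corollary}

These results are proved in Section~\ref{sec:6}.

\begin{remark}
Two difficulties have no analogue in \cite{ESZ}. First, \eqref{B} contains no parameter. The moduli of the surfaces cannot serve as one, since they are unknowns and come with equations of their own. We remove them by symmetry and use the integer $r$ instead. As $r\to\infty$, the quotient $\Om_r/D_r$ develops a cusp, and its eigenvalues fill up the essential spectrum $[\frac14,\infty)$, which contains $\frac23$. This accumulation is well known (see e.g.\ \cite{GJ}). We prove the quantitative form that we need.

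Second, because $r$ is discrete, an abstract bifurcation theorem gives nothing, and we must bound the quartic coefficient away from zero. We do this with two exact sum rules for the spectral coefficients of $u^2$. Identities of this kind were used to bound spectra in \cite{BH,Bon,KMP}.
\end{remark}

\begin{remark}
The second variation of $\cW$ at an Einstein metric is due to Kobayashi \cite{Kob}. Bhattacharya and Maity \cite{BM} observed that the stability of quadratic curvature functionals at products depends on the eigenvalues of the factors. In quadratic gravity, Lichnerowicz eigenmodes were used to locate branches of non-Einstein black holes \cite{LPPS}.
\end{remark}

\begin{remark}
Our metrics have negative Ricci curvature, and therefore no conformal Killing fields. We do not know whether there are simply connected examples, or examples with positive scalar curvature.
\end{remark}

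\subsection{Organization of the paper}
Section~\ref{sec:2} introduces the surfaces, their symmetries and the function spaces. In Section~\ref{sec:3} we describe the spectrum of the linearized equation near the threshold. Section~\ref{sec:4} reduces \eqref{B} to a scalar equation, with estimates that lose only powers of $\log r$. In Section~\ref{sec:5} we prove \eqref{1.4}, which makes the scalar equation solvable. The main results follow in Section~\ref{sec:6}. Appendix~\ref{sec:A} verifies an algebraic identity.

\section{Preliminaries}\label{sec:2}

We write $\Delta=\dv\operatorname{grad}\le0$, and $\Delta_L=\nabla^*\nabla+(\text{curvature terms})$ for the Lichnerowicz Laplacian. A circle denotes the trace-free part. A symmetric $2$-tensor is \emph{TT} if its trace and its divergence vanish. On a hyperbolic surface $S$, the TT tensors form the space $\cQ(S)$ of real parts of holomorphic quadratic differentials.

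\subsection{The Two Surfaces}\label{sec:2.1}

Let $T\subset\Hb$ be the triangle with all angles $\pi/4$. Send the reflections in its sides to the Pauli matrices $\sigma_1,\sigma_2,\sigma_3$. This defines a homomorphism of the reflection group of $T$ onto a group $G_1$ of order $16$. It is injective on the vertex stabilizers, and $\det\sigma_i=-1$. So its kernel acts freely on $\Hb$ and preserves orientation. The quotient is a surface $\Si$ of area $4\pi$, hence of genus $2$, on which $G_1$ acts by isometries. The subgroup generated by $\sigma_2,\sigma_3$ has index $2$. Let $\chi_1:G_1\to\{\pm1\}$ be the character with this kernel.

Next, label the sides of $\Om_r$ alternately by $1$ and $2$. Take copies of $\Om_r$ indexed by $n\in\Zb_2^2$, and glue the copies $n$ and $n+e_i$ along the sides labelled $i$. The result is the oriented surface $\Si_r$, with Euler characteristic $4-r$. The group $G_2=\Zb_2^2\rtimes D_r$ acts on it by isometries. Let $\chi_2$ be the character of $G_2$ which equals $1$ on $D_r$ and $-1$ on $e_1$ and $e_2$.

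A tensor field on either surface is called \emph{even} if it is $G_i$-invariant, and \emph{odd} if it transforms by $\chi_i$. Thus $\lambda_j(r)$ are the eigenvalues of $-\Delta$ on the odd functions on $\Si_r$.

By hyperbolic trigonometry, the inradius $a$ and the circumradius $b$ of $\Om_r$ satisfy
\begin{equation}\label{2.1}
\cosh a=\frac1{\sqrt2\,\sin(\pi/r)},\qquad \cosh b=\cot(\pi/r).
\end{equation}
In particular $a=\log r+O(1)$, $\,b-a\to\frac12\log2$, and $\sinh b<r/\pi$.

\begin{lemma}\label{lem2.1}
\begin{enumerate}
\item[(a)] The $\ker\chi_1$-invariant elements of $\cQ(\Si)$ form a line $\Rb Q$, and $Q$ is odd.
\item[(b)] The only $\ker\chi_2$-invariant element of $\cQ(\Si_r)$ is $0$.
\item[(c)] The injectivity radius of $\Si_r$ is at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the reflection group of a compact polygon with $m$ vertices. The holomorphic quadratic differentials invariant under its rotation subgroup correspond to those on the sphere with at most simple poles at $m$ given points. They form a space of complex dimension $m-3$, on which a reflection acts antilinearly. So the invariant TT tensors have real dimension $m-3$.

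The group $\ker\chi_1$ lifts to the reflection group of the quadrilateral obtained by doubling $T$ across its first side, while $G_1$ lifts to that of $T$. This gives (a). The group $\ker\chi_2$ contains the reflections in the sides of the triangle spanned by the centres of two adjacent copies of $\Om_r$ and a common vertex. Its angles are $\pi/r,\pi/r,\pi/2$. This gives (b).

By \eqref{2.1}, the lines carrying two sides of $\Om_r$ which are $m$ steps apart, $2\le m\le r-2$, have distance $d$ with
\[
\cosh d=\frac{\sin^2(\pi m/r)}{\sin^2(\pi/r)}-1\ge2 .
\]
So a disc of radius $1/2$ centred in $\Om_r$ meets at most two of these lines, and these are adjacent. Such a disc lies in the four copies of $\Om_r$ around one vertex, and it embeds in $\Si_r$.
\end{proof}

We normalize $\int_\Si|Q|^2=1$. On $M_r$ we work with tensors invariant under
\[
\Ga:=\{(\gamma_1,\gamma_2)\in G_1\times G_2:\ \chi_1(\gamma_1)=\chi_2(\gamma_2)\}.
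\]
They are sums of products of two even or of two odd fields. Those of the first kind are invariant under all of $G_1\times G_2$, and we call them \emph{even}. The tensor $\xi$ is $\Ga$-invariant and TT, and it changes sign under $(G_1\times G_2)\setminus\Ga$.

\subsection{Function Spaces}\label{sec:2.2}

Let $\norm\cdot_m$ be the norm of the Sobolev space $H^m(M_r,g_0)$, and $(\cdot,\cdot)$ the $L^2$ product. The curvature of $g_0$ is parallel, and by Lemma~\ref{lem2.1}(c) the injectivity radius is bounded below. Hence the Sobolev and elliptic estimates on $M_r$ and on $\Si_r$ are uniform in $r$. In particular,
\begin{equation}\label{2.2}
\norm h_{C^{m-3}}\le C_m\norm h_m,\qquad \norm{h\otimes h'}_6\le C\norm h_6\norm{h'}_6 .
\end{equation}
Let
\[
A:=\Delta_L+2
\]
be the Einstein operator of $g_0$ on symmetric $2$-tensors. We will see that $A\ge0$. So $\norm h_{2m}$ is uniformly equivalent to $\norm{(A+1)^mh}_0$.

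Let $\Pi$ be the orthogonal projection onto the TT tensors. Since $g_0$ is Einstein, $\Pi$ commutes with $A$, and so it is uniformly bounded on $H^{2m}$. Every symmetric tensor $k$ decomposes as
\begin{equation}\label{2.3}
k=\Pi k+\cL_Xg_0+fg_0,\qquad \norm X_1+\norm f_0\le C\norm k_0 .
\end{equation}
The estimate follows from $\Ric(g_0)=-g_0$, which gives
\[
\norm{(\cL_Xg_0)^\circ}_0^2=2\norm{\nabla X}_0^2+\norm{\dv X}_0^2+2\norm X_0^2 .
\]

\subsection{The Energy and its Gradient}\label{sec:2.3}

By the Chern--Gauss--Bonnet formula, $\cW=32\pi^2\chi(M)+2\cE$, where $\cE=\int(|\Ric|^2-\frac13R^2)\,dv$. In terms of $S:=\Ric+g$,
\begin{equation}\label{2.4}
\cE(g)=\int\Big(|S|^2-\tfrac13(\tr S)^2\Big)dv_g+\tfrac23\int(R+2)\,dv_g .
\end{equation}
Define $F(h)$ by $d\cE_{g_0+h}(k)=(F(h),k)$. Then $g_0+h$ solves \eqref{B} if and only if $F(h)=0$, and $F(0)=0$. The invariance of $\cE$ gives
\begin{equation}\label{2.5}
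\big(F(h),\ \cL_X(g_0+h)+f(g_0+h)\big)=0\qquad\text{for all }X,f .
\end{equation}

The map $F$ is a convergent power series in $h,\nabla h,\dots,\nabla^4h$, with parallel coefficients which do not depend on $r$. By \eqref{2.2}, it extends to a holomorphic map from a ball of fixed radius in the complexified $H^{10}$ to $H^6$, with a uniform bound. So $N(h):=F(h)-F'(0)h$ satisfies, on a ball of fixed radius,
\begin{equation}\label{2.6}
\norm{N(h)-N(h')}_6\le C\big(\norm h_{10}+\norm{h'}_{10}\big)\norm{h-h'}_{10}.
\end{equation}
We write the Taylor series of the energy with symmetric multilinear forms:
\[
\cE(g_0+h)=\cE(g_0)+\cE_2(h,h)+\cE_3(h,h,h)+\cE_4(h,h,h,h)+\dots
\]

\section{Linearized Bach Equation}\label{sec:3}

Let $h$ be TT. The linearization of $S$ at $g_0$ in the direction $h$ is $\frac12Ah$, which is trace-free. The quadratic part of $\int(R+2)\,dv$ is $-\frac14(h,Ah)$; see \cite[1.174, 4.60]{Besse}. By \eqref{2.5}, $\cE_2$ annihilates the tensors $\cL_Xg_0+fg_0$. Hence \eqref{2.4} gives the formula of \cite{Kob}:
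\begin{equation}\label{3.1}
F'(0)=\tfrac12A\big(A-\tfrac23\big)\Pi,\qquad \cE_2(h,k)=\tfrac12(F'(0)h,k).
\end{equation}

\subsection{Weitzenb\"ock-type Formula}\label{sec:3.1}

\begin{proposition}\label{prop3.1}
We have $A\ge0$. On $\Ga$-invariant tensors, the spectrum of $A$ below $2$ consists of the $\lambda_j(r)<2$, counted with multiplicity. The eigentensors are $u_jQ$, where $u_j$ are the odd eigenfunctions on $\Si_r$. On even tensors, $A\ge2$.
\end{proposition}

\begin{proof}
On trace-free symmetric tensors on a surface of curvature $-1$ we have the Weitzenb\"ock formula
\begin{equation}\label{3.2}
(\Delta_L+2)h=2(\delta^*\delta h)^\circ,\qquad \delta=-\dv .
\end{equation}
So $\Delta_L=-2$ on $\cQ$, which is the lowest Landau level in this setting. The orthogonal complement of $\cQ$ is the range of $X\mapsto(\delta^*X)^\circ$. This map intertwines the Hodge Laplacian with $\Delta_L$, so $\Delta_L\ge0$ on the complement.

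On $M_r$, the symmetric $2$-tensors split into the parallel subbundles
\[
\Rb g_1\oplus\Rb g_2\oplus(T^*\Si\otimes T^*\Si_r)\oplus S^2_0T^*\Si\oplus S^2_0T^*\Si_r .
\]
On each of them, $\Delta_L$ is the sum of the Lichnerowicz Laplacians of the two factors. On functions and $1$-forms, these are Hodge Laplacians. It follows that $A\ge2$ on the orthogonal complement of
\[
\big(\cQ(\Si)\otimes L^2(\Si_r)\big)\oplus\big(L^2(\Si)\otimes\cQ(\Si_r)\big).
\]
On each of these two summands, $A$ acts as $-\Delta$ on the scalar factor. By Lemma~\ref{lem2.1}, their $\Ga$-invariant elements are the products of $Q$ with odd functions, and none of these is even.
\end{proof}

In particular $A\xi=\lambda\xi$ and $\norm\xi_m\le C_m$. Since $\norm\xi_0^2=4$, we get for every tensor $k$
\begin{equation}\label{3.3}
\cE_2(\xi,k)=\tfrac14\eps\,(\xi,k),\qquad \cE_2(\xi,\xi)=\eps .
\end{equation}

\subsection{Eigenvalues of Right-angled Polygons}\label{sec:3.2}

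\begin{proposition}\label{prop3.2}
\begin{enumerate}
\item[(a)] There are infinitely many admissible $r$.
\item[(b)] For large $r$, at most one $\lambda_j(r)$, counted with multiplicity, satisfies $|\lambda_j(r)-\frac23|<1/\log r$.
\item[(c)] For large admissible $r$, we have $\int_{\Si_r}u^4\ge c(\log r)^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Use polar coordinates $(\rho,\theta)$ about the centre $o$ of $\Om_r$. For $\mu\in[\frac12,1]$, let $\varphi_\mu(\rho)$ be the radial solution of $-\Delta\varphi=\mu\varphi$ on $\Hb$ with $\varphi_\mu(0)=1$. Put $k=(\mu-\frac14)^{1/2}$. Then $v=(\sinh\rho)^{1/2}\varphi_\mu$ solves
\[
v''+\Big(k^2+\frac1{4\sinh^2\rho}\Big)v=0 .
\]
Write $kv=I\sin\vartheta$ and $v'=I\cos\vartheta$, with $I>0$ and $\vartheta(0)=0$. Then $\vartheta'-k$ and $(\log I)'$ are $O(\sinh^{-2}\rho)$. Hence $v$ is bounded and
\begin{equation}\label{3.4}
\vartheta(\rho,k)=k\rho+\vartheta_\infty(k)+o(1)\qquad(\rho\to\infty),
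\end{equation}
both uniformly in $\mu$, with $\vartheta_\infty$ continuous.

By Sturm's theorem, the disc of radius $\rho$ has $\lfloor\vartheta(\rho,k)/\pi\rfloor$ radial Dirichlet eigenvalues not exceeding $\mu$. A $D_r$-invariant function $f$ on the disc of radius $b$, with zero mean on each circle, contains only angular frequencies $\ge r$. Since $\sinh b<r/\pi$, it satisfies
\begin{equation}\label{3.5}
\int|\nabla f|^2\ge\pi^2\int f^2 .
\end{equation}
So domain monotonicity gives, for $n_r(\mu):=\#\{j:\lambda_j(r)\le\mu\}$,
\begin{equation}\label{3.6}
\lfloor\vartheta(a,k)/\pi\rfloor\le n_r(\mu)\le\lfloor\vartheta(b,k)/\pi\rfloor .
\end{equation}

2. Let $k_\pm$ correspond to $\mu_\pm=\frac23\pm1/\log r$, and let $k_0=(5/12)^{1/2}$. By \eqref{3.4} and \eqref{2.1},
\[
\vartheta(b,k_+)-\vartheta(a,k_-)\longrightarrow\tfrac12k_0\log2+k_0^{-1}<\pi .
\]
By \eqref{3.6}, $n_r(\mu_+)-n_r(\mu_-)\le1$ for large $r$. This proves (b).

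3. Claim: $\lambda_j(r)\le(1+C/r)\lambda_j(r+2)$ for all $j$ and $r$.

The $\lambda_j(r)$ are the eigenvalues of the triangle $\Om_r/D_r$, with the Dirichlet condition on the side opposite to $o$ and the Neumann condition on the other two. In the Klein model the metric is
\[
\frac{dx^2+dy^2}{D}+\frac{(x\,dx+y\,dy)^2}{D^2},\qquad D=1-x^2-y^2 .
\]
The triangle has vertices $(0,0)$, $(t_r,0)$, $(t_r,t_r\tan\frac\pi r)$, where $t_r^2=\cos\frac{2\pi}r$. On it, $D\ge\pi^2/r^2$ and $|y|\le C/r$. The linear map onto the triangle for $r+2$ multiplies $x$ by $1+O(r^{-3})$ and $y$ by $1+O(r^{-1})$. It changes $D$ by $O(r^{-3})=O(D/r)$. It changes $x\,dx+y\,dy$ by a form of Euclidean length $O(r^{-2})=O(\sqrt D/r)$. So it is bi-Lipschitz with constant $1+O(1/r)$, and the claim follows from the min-max principle.

For fixed $j$, \eqref{3.6} shows that $\lambda_j(r)\le\frac12$ for all large $r$. For fixed $r$, $\lambda_j(r)\to\infty$ as $j\to\infty$. So for large $j$ there is a largest even $r=r_j$ with $\lambda_j(r)>\frac23$, and $r_j\to\infty$. By the claim, $\lambda_j(r_j)\le\frac23+C/r_j$. This proves (a).

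4. Normalize for the moment $\int_{\Om_r}u^2=1$, and extend $u|_{\Om_r}$ by zero to the disc of radius $b$. Let $\bar u(\rho)$ be its mean on circles. We have $\int|\nabla u|^2=\lambda<1$. By \eqref{3.5}, $\int(u-\bar u)^2<\frac19$. Since $\bar u(b)=0$, for large $r$
\[
\int_{a<\rho<b}\bar u^2\le\frac{\sinh b}{\sinh a}(b-a)^2\int|\nabla\bar u|^2<\frac15 .
\]
Hence $\int_{\rho<a}\bar u^2\ge\frac12$. For $\rho<a$ we have $\bar u=u(o)\varphi_\lambda$, and $\int_{\rho<a}\varphi_\lambda^2\le Ca$ because $v$ is bounded. So $u(o)^2\ge c/\log r$, and
\[
\int_{\Om_r}u^4\ge\int_{\rho<1}\bar u^4\ge c\,u(o)^4 .
\]
This proves (c).
\end{proof}

\section{Bifurcation Analysis}\label{sec:4}

From now on, $r$ is large and admissible, and $\ell:=\log r$. Let $\Pi'$ be the orthogonal projection onto the $\Ga$-invariant TT tensors orthogonal to $\xi$.

\subsection{Lyapunov--Schmidt Reduction}\label{sec:4.1}

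We have $\lambda_j(r)\ge\frac14$, since $\Om_r$ is a domain in $\Hb$. By Propositions~\ref{prop3.1} and \ref{prop3.2}(b), the spectrum of $A$ on the range of $\Pi'$ lies in $[\frac14,\infty)$, at distance at least $1/\ell$ from $\frac23$. So \eqref{3.1} gives
\begin{equation}\label{4.1}
\norm{F'(0)^{-1}\Pi'}_{H^6\to H^{10}}\le C\ell .
\end{equation}

\begin{lemma}\label{lem4.1}
There is $s_0=c/\ell$ such that, for complex $|s|\le s_0$, the equation
\begin{equation}\label{4.2}
\Pi'F(s\xi+v)=0,\qquad v=\Pi'v,
\end{equation}
has a unique solution $v=v(s)$ with $\norm v_{10}\le s_0$. It is holomorphic in $s$, real for real $s$, and $\norm{v(s)}_{10}\le C\ell|s|^2$. The function
\[
\Phi(s):=\cE(g_0+s\xi+v(s))-\cE(g_0)
\]
is even in $s$, and for $|s|\le s_0/2$
\begin{equation}\label{4.3}
\Phi(s)=\eps s^2-\beta(r)s^4+O(\ell^4|s|^6),\qquad \Phi'(s)=2\eps s-4\beta(r)s^3+O(\ell^4|s|^5).
\end{equation}
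Here
\begin{equation}\label{4.4}
-\beta(r):=\min\{J(k):k\text{ even and TT}\},
\end{equation}
where $J(k):=\cE_2(k,k)+3\cE_3(\xi,\xi,k)+\cE_4(\xi,\xi,\xi,\xi)$.
\end{lemma}

\begin{proof}
1. The map $F$ commutes with the isometries of $g_0$. Eq.~\eqref{4.2} is equivalent to
\[
v=-F'(0)^{-1}\Pi'N(s\xi+v).
\]
By \eqref{2.6} and \eqref{4.1}, the right side is a contraction of the ball $\norm v_{10}\le s_0$ if $c$ is small. This gives existence, uniqueness, holomorphy, reality and the bound on $v$.

2. Let $\iota\in(G_1\times G_2)\setminus\Ga$. Since $\iota^*\xi=-\xi$, uniqueness gives $v(-s)=\iota^*v(s)$. Hence $\Phi(-s)=\Phi(s)$, and $v(s)=s^2v_2+O(s^3)$ with $v_2$ an even tensor. Since $\cE_2(\xi,v(s))=0$ by \eqref{3.3}, the coefficients of $s^2$ and $s^4$ in $\Phi$ are $\eps$ and $J(v_2)$.

At order $s^2$, \eqref{4.2} says that $v_2$ is a critical point of $J$ on the range of $\Pi'$. This range contains all even TT tensors, and on these $\cE_2$ is positive definite, because $A\ge2$. So $J(v_2)$ is the minimum in \eqref{4.4}.

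3. We have $|\Phi(s)|\le Cs_0^2$ for $|s|\le s_0$. By the Cauchy estimates, the coefficient of $s^{2m}$ is at most $Cs_0^{2-2m}$ in modulus. This gives the remainders in \eqref{4.3}.
\end{proof}

\subsection{The Bifurcation Equation}\label{sec:4.2}

\begin{proposition}\label{prop4.2}
Let $s$ be real and $|s|\le s_0/2$. If
\begin{equation}\label{4.5}
\Phi'(s)=0,
\end{equation}
then $g=g_0+s\xi+v(s)$ is a real-analytic solution of \eqref{B}.
\end{proposition}

\begin{proof}
1. Put $h=s\xi+v(s)$, so that $\norm h_{10}\le C/\ell$. By \eqref{4.2}, $\Phi'(s)=(F(h),\xi)$. Since $F(h)$ is $\Ga$-invariant, \eqref{4.2} and \eqref{4.5} give $\Pi F(h)=0$. So $F(h)=\cL_Xg_0+fg_0$ as in \eqref{2.3}. By \eqref{2.5},
\[
\norm{F(h)}_0^2=-\big(F(h),\cL_Xh+fh\big)\le C\norm h_{C^1}\norm{F(h)}_0^2 .
\]
For large $r$ this forces $F(h)=0$.

2. Since $h$ is TT, it also solves
\[
F(h)+\delta^*\nabla^*\nabla\delta h+(\Delta^2\tr h)\,g_0=0,
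\]
where the last two terms are formed with $g_0$. At $h=0$, the principal symbols of the three terms are non-negative and, by \eqref{3.1}, have no common kernel. So this system is elliptic for small $h$. It is analytic, and $h\in C^7$. Solutions of this regularity of analytic elliptic systems are analytic \cite{Morrey}.
\end{proof}

\section{Solvability of the Bifurcation Equation}\label{sec:5}

By \eqref{4.3}, we can solve \eqref{4.5} once we have a good lower bound on $\beta(r)$. In this section, $\approx$ denotes equality up to $O(r^{-1/2})$.

\begin{proposition}\label{prop5.1}
For large admissible $r$,
\[
\beta(r)\ge\frac1{720\pi}\int_{\Si_r}u^4-Cr^{-1/2}.
\]
\end{proposition}

Together with Proposition~\ref{prop3.2}(c), this gives \eqref{1.4}. Since \eqref{4.4} is a minimum, the proof needs only one good family of trial metrics. The next lemma frees us from the TT condition.

\begin{lemma}\label{lem5.2}
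Let $g^s=g_0+s\xi+s^2k+s^3k'+\dots$ be a smooth family of metrics, with $k$ even and $\norm k_0+\norm{k'}_0\le C$. Let $J_*$ be the coefficient of $s^4$ in $\cE(g^s)$. Then $-\beta(r)\le J_*+Cr^{-1/2}$.
\end{lemma}

\begin{proof}
By \eqref{3.3} and \eqref{1.2}, $J_*=J(k)+2\cE_2(\xi,k')\approx J(k)$. Decompose $k$ as in \eqref{2.3}. The terms of order $s^2$ in \eqref{2.5}, with $h=s\xi$, give
\[
3\cE_3(\xi,\xi,\cL_Xg_0+fg_0)=-2\cE_2(\xi,\cL_X\xi+f\xi)\approx0 .
\]
Also $\cE_2(k,k)=\cE_2(\Pi k,\Pi k)$. So $J(k)\approx J(\Pi k)\ge-\beta(r)$.
\end{proof}

\subsection{The Trial Metrics}\label{sec:5.1}

We identify symmetric tensors on $\Si$ with endomorphisms by means of $g_1$. Let $w$ be an even function on $M_r$, and $Z$ an even section of $S_0^2T^*\Si$. Put
\begin{equation}\label{5.1}
g^s=\gamma+g_2,\qquad \gamma=e^{2\omega}g_1e^{2Z_s},\qquad \omega=s^2w,\qquad Z_s=suQ+s^2Z .
\end{equation}
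So $\gamma$ is a family of metrics on $\Si$, parametrized by $\Si_r$, with area form $e^{2\omega}dv_{g_1}$. Indices $i,j$ refer to $\Si$ and indices $a,b$ to $\Si_r$. We write $\Delta_1,d_1$ and $\Delta_2,d_2$ for the operators of the two factors, and $P:=|Q|^2$.

\begin{lemma}\label{lem5.3}
For the family \eqref{5.1},
\begin{equation}\label{5.2}
\begin{aligned}
J_*=\int_{M_r}\Big\{&|B|^2+2|B'|^2+2\Theta^2-\tfrac13(\tr B+2\Theta)^2+|\Delta_2Z|^2-\tfrac23|d_2Z|^2\\
&+\tfrac43|d_2w|^2+2Pw\big(\lambda^2u^2-\tfrac23|du|^2+\lambda\Delta_2(u^2)\big)\Big\}\,dv_{g_0},
\end{aligned}
\end{equation}
where
\begin{align*}
B_{ab}&=-2\nabla_a\nabla_bw-P\,\partial_au\,\partial_bu,\\
B'_{ai}&=\partial_a\big(-\tfrac14u^2\partial_iP+(\dv Z)_i-\partial_iw\big),\\
\Theta&=-\tfrac14u^2\Delta_1P+\dv\dv Z+(2-\Delta_1-\Delta_2)w .
\end{align*}
\end{lemma}

\begin{proof}
1. Let $k_a=\frac12\gamma^{-1}\partial_a\gamma$, and let $\kappa$ be the Gauss curvature of $\gamma$. The Ricci tensor of $\gamma+g_2$ is given by the standard formulas
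\begin{align*}
\Ric_{ab}&=-(g_2)_{ab}-\nabla_a\tr k_b-\tr(k_ak_b),\\
\Ric_{ai}&=(\dv_\gamma k_a)_i-\partial_i\tr k_a,\\
\Ric^i_j&=\kappa\delta^i_j-(\nabla^ak_a+(\tr k^a)k_a)^i_j .
\end{align*}
Write $\omega_a=\partial_a\omega$ and $k_a=\omega_a\mathbf 1+K_a$, where $K_a=\frac12e^{-2Z_s}\partial_ae^{2Z_s}$ is trace-free. Then
\begin{equation}\label{5.3}
\begin{aligned}
S_{ab}&=-2\nabla_a\nabla_b\omega-2\omega_a\omega_b-\tr(K_aK_b),\\
S_{ai}&=(\dv_\gamma K_a)_i-\partial_i\omega_a,\\
S^i_j&=(1+\kappa-\Delta_2\omega-2|d_2\omega|^2)\,\delta^i_j-(\nabla^aK_a+2\omega^aK_a)^i_j .
\end{aligned}
\end{equation}
We take the trace, integrate by parts on $\Si_r$, and use the Gauss--Bonnet formula on $\Si$. This gives
\begin{equation}\label{5.4}
\int(R+2)\,dv_{g^s}=\text{const}+\int e^{2\omega}\big(2|d_2\omega|^2-\tr(K^aK_a)\big)\,dv_{g_0}.
\end{equation}

2. Consider the metrics $\gamma_t=g_1e^{2tQ}$ on $\Si$. They have the same area form. The variation of the Christoffel symbols gives $\partial_t(\dv_{\gamma_t}Q)=-\frac12d\tr(Q^2)$, and so
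\[
\dv_{\gamma_t}Q=-\tfrac t2\,dP .
\]
The derivative of the Gauss curvature of $\gamma_t$ is $\dv_{\gamma_t}\dv_{\gamma_t}Q$. So this curvature equals $-1-\frac{t^2}4\Delta_1P+O(t^3)$. We put $t=su$ and add the linear contributions of $s^2Z$ and $s^2w$. By \eqref{5.3}, up to $O(s^3)$,
\[
S_{ab}=s^2B_{ab},\qquad S_{ai}=s^2B'_{ai},\qquad 1+\kappa-\Delta_2\omega-2|d_2\omega|^2=s^2\Theta .
\]
Inserted in \eqref{2.4}, these give the first four terms of \eqref{5.2}.

3. The terms of order $s$ in $Z_s$ and $\partial_aZ_s$ commute. Hence
\[
K_a=\partial_aZ_s-[Z_s,\partial_aZ_s]+O(s^4),
\]
where the commutator is antisymmetric and $O(s^3)$. A symmetric matrix times an antisymmetric one has zero trace. So, up to $O(s^5)$ and a constant, the remaining terms of \eqref{2.4} are
\[
\int e^{2\omega}\Big(|\Delta_2Z_s+2\omega^a\partial_aZ_s|^2-\tfrac23|d_2Z_s|^2+\tfrac43|d_2\omega|^2\Big)dv_{g_0}.
\]
Here we used \eqref{5.4}. Since $\Delta_2u=-\lambda u$, the coefficient of $s^4$ in the integrand is
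\[
|\Delta_2Z|^2-\tfrac23|d_2Z|^2+\tfrac43|d_2w|^2+2Pw(\lambda^2u^2-\tfrac23|du|^2)-2\lambda P\,d_2w\cdot d(u^2).
\]
One more integration by parts gives \eqref{5.2}.
\end{proof}

Next we diagonalize \eqref{5.2}. Expand
\[
P=\sum_{m\ge0}c_m\phi_m,\qquad u^2=\sum_{n\ge0}e_n\psi_n,
\]
in orthonormal even eigenfunctions, with $-\Delta_1\phi_m=x_m\phi_m$ and $-\Delta_2\psi_n=y_n\psi_n$. We have $x_0=0$ and $c_0^2=1/(4\pi)$. By \eqref{2.2}, $\norm{u^2}_6\le C$, so
\begin{equation}\label{5.5}
\sum_{m,n}c_m^2e_n^2(1+x_m+y_n)^3\le C .
\end{equation}
If $-\Delta\phi=x\phi$ on a hyperbolic surface and $\int\phi^2=1$, then
\begin{equation}\label{5.6}
\dv\Ho\phi=-\tfrac{x+2}2\,d\phi,\qquad \int|\Ho\phi|^2=\tfrac{x(x+2)}2 .
\end{equation}
The trace and the trace-free part of $du\otimes du$ are
\begin{equation}\label{5.7}
|du|^2=\sum_ne_n\big(\lambda-\tfrac{y_n}2\big)\psi_n,\qquad (du\otimes du)^\circ=\sum_ne_n\frac\lambda{y_n+2}\Ho\psi_n .
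\end{equation}
The first formula is the identity $|du|^2=(\lambda+\frac12\Delta)u^2$. In the second, both sides have divergence $-\frac\lambda2d(u^2)$. Their difference is therefore an even TT tensor, which vanishes by Lemma~\ref{lem2.1}(b).

Given bounded functions $\hat w(x,y)$ and $\zeta(x,y)$, we choose
\[
w=\sum c_me_n\,\hat w(x_m,y_n)\,\phi_m\psi_n,\qquad Z=\sum c_me_n\,\frac{2\zeta(x_m,y_n)}{x_m+2}\,\psi_n\Ho\phi_m .
\]
These fields are smooth, even, and uniformly bounded in $L^2$. Since $uQ$ is uniformly bounded, Lemma~\ref{lem5.2} applies to \eqref{5.1}. Put
\[
p:=\zeta+\hat w+\tfrac14,\qquad \tau:=\tfrac23-\tfrac y2,\qquad \eta:=\frac{2y(y-\frac23)}{x+2}.
\]
By \eqref{1.2} and \eqref{5.5}, we may replace $\lambda$ by $\frac23$ in \eqref{5.2} and \eqref{5.7}, at the cost of an error $O(r^{-1/2})$. Then the $(m,n)$ components, divided by $c_me_n$, are
\begin{align*}
\tr B&:\ (2y\hat w-\tau)\,\phi\psi, & B^\circ&:\ -\Big(2\hat w+\frac2{3(y+2)}\Big)\phi\,\Ho\psi,\\
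\Theta&:\ \big(xp+(y+2)\hat w\big)\,\phi\psi, & B'&:\ -p\,d\psi\otimes d\phi .
\end{align*}
The terms of \eqref{5.2} that involve only $Z$ contribute $x\eta\zeta^2$, and its second line contributes $\frac43y\hat w^2-\frac23y\hat w$. Adding up with the help of \eqref{5.6}, we find
\[
J_*\approx\sum_{m,n}c_m^2e_n^2\,\cR(x_m,y_n),
\]
where
\begin{equation}\label{5.8}
\begin{aligned}
\cR={}&\tfrac23(y+2)^2\hat w^2-\tfrac19(3y^2+2y-16)\hat w+\tfrac16\tau^2+\frac{2y}{9(y+2)}\\
&+x\Big[\tfrac43p\big((2-y)\hat w+\tau\big)+\big(\tfrac23x+2y\big)p^2+\eta\zeta^2\Big].
\end{aligned}
\end{equation}
This is a quadratic polynomial in $(\hat w,p)$. We evaluate it at its critical point. Let
\[
U=\frac{y(y+\frac23)}{4(y+2)(x+y+2)},\qquad V=\frac{y-\frac23}{2(y+2)(x+y+\frac43)},
\]
and take
\begin{equation}\label{5.9}
\hat w=-\frac1{3(y+2)}-U+\big(y+\tfrac43\big)V,\qquad p=-2U+2(y+1)V .
\end{equation}
These functions are bounded for $x,y\ge0$. As we verify in Appendix~\ref{sec:A}, they give
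\begin{equation}\label{5.10}
\cR=\tfrac14\big(y-\tfrac89\big)+\frac y{3(y+2)}\left[\frac{(y+\frac23)^2}{4(x+y+2)}-\frac{(y+\frac43)(y-\frac23)}{x+y+\frac43}\right].
\end{equation}

\subsection{Sum Rules}\label{sec:5.2}

The function \eqref{5.10} changes sign, so we need information on the weights $e_n^2$. For a function $f$ of the variable $Y=3y$, write
\[
\br f:=\sum_ne_n^2f(3y_n).
\]
In particular $\br1=\int_{\Si_r}u^4$.

\begin{lemma}\label{lem5.4}
We have $\br{Y-\frac83}\approx0$ and $\br{Y^3-15Y^2+62Y-64}\approx0$.
\end{lemma}

\begin{proof}
Let $q=|du|^2$. Integration by parts gives $\int u^2q=\frac\lambda3\int u^4$. By \eqref{5.7}, this says that $\br{Y-4\lambda}=0$, which proves the first relation.

For the second, we use Bochner's formula
\[
\tfrac12\Delta q=|\Ho u|^2+\tfrac{\lambda^2}2u^2-(\lambda+1)q .
\]
The square of a trace-free symmetric $2\times2$ matrix is a multiple of the identity. Hence
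\[
q\,|\Ho u|^2=2\,|\Ho u(\nabla u,\cdot)|^2=\tfrac12\big|d\big(q+\tfrac\lambda2u^2\big)\big|^2 .
\]
We multiply Bochner's formula by $2q$ and integrate, to get
\[
\int\Big(|dq|^2+\big|d\big(q+\tfrac\lambda2u^2\big)\big|^2+\lambda^2u^2q-2(\lambda+1)q^2\Big)=0 .
\]
Now insert \eqref{5.7}, replace $\lambda$ by $\frac23$ using \eqref{5.5}, and multiply by $108$. The result is
\[
\big\langle Y(4-Y)^2+Y(6-Y)^2+8(4-Y)-10(4-Y)^2\big\rangle\approx0 .
\]
The polynomial in the brackets equals $2(Y^3-15Y^2+62Y-64)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop5.1}]
1. Replacing $x+y+2$ by $x+y+\frac43$ in \eqref{5.10} can only increase $\cR$. So
\[
\cR\le\tfrac1{12}\big(Y-\tfrac83\big)+\frac19\,\frac{Y+4}{3x+Y+4}\,H(Y),
\]
where
\begin{equation}\label{5.11}
H(Y):=\frac{Y(9-Y-\frac34Y^2)}{(Y+4)(Y+6)}=-\frac34Y+\frac{13}2-\frac2{Y+4}-\frac{36}{Y+6}.
\end{equation}
Let $Y_0$ be the positive root of $9-Y-\frac34Y^2$. Then $H\ge0$ on $[0,Y_0]$ and $H\le0$ on $[Y_0,\infty)$. The factor in front of $H$ is non-decreasing in $Y$, so we may replace it by its value at $Y_0$. By Lemma~\ref{lem5.4},
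\begin{equation}\label{5.12}
J_*\le\frac{\br H}9\sum_mc_m^2\,\frac{Y_0+4}{3x_m+Y_0+4}+Cr^{-1/2}.
\end{equation}
The sum lies between $c_0^2=1/(4\pi)$ and $\int_\Si P^2$.

2. For $Y\ge0$ we have
\begin{gather*}
\frac1{Y+4}\ge\frac3{20}-\frac9{400}\Big(Y-\frac83\Big),\\
0\le\frac{(Y-2)^2(2Y-5)^2}{Y+6}=4(Y^3-15Y^2+62Y-64)+233\Big(Y-\frac83\Big)-\frac{6566}3+\frac{18496}{Y+6}.
\end{gather*}
Note that $6566/(3\cdot18496)>17/144$. So Lemma~\ref{lem5.4} gives
\[
\Big\langle\frac1{Y+4}\Big\rangle\ge\frac3{20}\br1-Cr^{-1/2},\qquad \Big\langle\frac1{Y+6}\Big\rangle\ge\frac{17}{144}\br1-Cr^{-1/2}.
\]
By \eqref{5.11},
\[
\br H\le\Big(-2+\frac{13}2-\frac3{10}-\frac{17}4\Big)\br1+Cr^{-1/2}=-\frac1{20}\br1+Cr^{-1/2}.
\]
Inserting this into \eqref{5.12}, we obtain $J_*\le-\br1/(720\pi)+Cr^{-1/2}$. Lemma~\ref{lem5.2} completes the proof.
\end{proof}

\section{Asymptotics and Geometry of the Non-trivial Solutions}\label{sec:6}

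\begin{proof}[Proof of Theorem~\ref{thm1.2}]
1. The first statement is Proposition~\ref{prop3.2}(a), and \eqref{1.4} was proved in Section~\ref{sec:5}. Put $s_*=(\eps/2\beta(r))^{1/2}$. By \eqref{1.2} and \eqref{1.4},
\[
0<s_*^2\le C\ell^2r^{-1/2},
\]
so $2s_*<s_0/2$ for large $r$. For $0<s\le2s_*$, \eqref{4.3} gives
\[
\frac{\Phi'(s)}{2\eps s}=1-\frac{s^2}{s_*^2}+O\big(\ell^8r^{-1/2}\big).
\]
By the intermediate value theorem, \eqref{4.5} has a root $s>0$ which satisfies \eqref{1.6}. Proposition~\ref{prop4.2} then gives a real-analytic solution $g=g_0+h$ of \eqref{B}, with $h=s\xi+v(s)$. Lemma~\ref{lem4.1} gives \eqref{1.5}. By \eqref{2.2}, $\norm h_{C^7}\le Cs\to0$.

2. For $g_0$ we have $|W^+|^2=|W^-|^2=\frac83$ everywhere. So (a) holds for large $r$.

3. To prove (b), we use the obstruction tensor of \cite{Listing,GN}, whose derivation we recall. Suppose that $e^{2f}g$ is Einstein on an open set. Then its trace-free Ricci tensor and the divergence of its Weyl tensor vanish there. In terms of $g$, this means that
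\[
\Ric^\circ=2(\nabla^2f-df\otimes df)^\circ,\qquad \nabla^lW_{lijk}+(\nabla^lf)\,W_{lijk}=0 .
\]
In dimension four, $W_{lijk}W_m{}^{ijk}=\frac14|W|^2g_{lm}$. So the second equation forces $df=\Upsilon$, where
\[
\Upsilon_m:=-4|W|^{-2}W_m{}^{ijk}\nabla^lW_{lijk}.
\]
By (a), $\Upsilon$ is defined on all of $M_r$. Hence the tensor
\[
\cO(g):=\Ric^\circ-2(\delta^*\Upsilon-\Upsilon\otimes\Upsilon)^\circ
\]
is real-analytic on $M_r$, and it vanishes on every open set on which $g$ is conformally Einstein. Since $M_r$ is connected, it is enough to show that $\cO(g)\not\equiv0$.

At $g_0$, both $\Upsilon$ and $\cO$ vanish. Like $F$, the map $h\mapsto\cO(g_0+h)$ is a power series in $h,\dots,\nabla^4h$ with parallel coefficients. So, for our TT tensor $h$,
\[
\cO(g_0+h)=\tfrac12Ah-2(\delta^*\dot\Upsilon)^\circ+O_{L^2}(\norm h_{10}^2),
\]
where $\dot\Upsilon$ is the linearization of $\Upsilon$. The middle term is orthogonal to the TT tensor $\xi$. Also $(Av(s),\xi)=\lambda(v(s),\xi)=0$. Therefore
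\[
(\cO(g),\xi)=2\lambda s+O(s^2),
\]
which is not zero for large $r$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1.1}]
Take $p=(r-2)/2$ with $r$ large and admissible, and apply Theorem~\ref{thm1.2}. The convergence in $C^7$ was shown in Step 1 above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1.3}]
We have $\cW(g)-\cW(g_0)=2\Phi(s)$. So \eqref{1.7} follows from \eqref{4.3}, \eqref{1.4} and \eqref{1.6}. The excess $E_r:=\cW(g)-\cW(g_0)$ is positive and tends to $0$ along the admissible $r$.

Choose large admissible $r_1,\dots,r_N$, with genera $p_i=(r_i-2)/2$, such that the numbers $E_{r_i}/(p_i-1)$ are distinct. Choose $p$ such that $p-1$ is a positive common multiple of the $p_i-1$. The surface of genus $p$ covers each $\Si_{r_i}$ with degree $(p-1)/(p_i-1)$. Pull the $N$ solutions back to the product $M$ of the surfaces of genera $2$ and $p$. The properties (a), (b) and \eqref{B} are local, so they are preserved. The energies of the pulled-back metrics are
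\[
\tfrac{64}3\pi^2\chi(M)+(p-1)\frac{E_{r_i}}{p_i-1},
\]
and these are pairwise different.
\end{proof}

\appendix

\section{Proof of \eqref{5.10}}\label{sec:A}

Put $\nu=3y^2+2y-16$. Let $\hat w$ and $p$ be as in \eqref{5.9}. Then
\[
\zeta=p-\hat w-\tfrac14=(x+2)\,\frac{y+\frac23}{y+2}\left[\frac1{4(x+y+2)}-\frac1{2(x+y+\frac43)}\right],
\]
and so
\[
\eta\zeta=2\big(y-\tfrac23\big)U-2y\big(y+\tfrac23\big)V .
\]
We eliminate $x$ by the relations
\begin{equation}\label{A.1}
xU=\frac{y(y+\frac23)}{4(y+2)}-(y+2)U,\qquad xV=\frac{y-\frac23}{2(y+2)}-\big(y+\tfrac43\big)V .
\end{equation}
The polynomial \eqref{5.8} is stationary in $p$ and $\hat w$ if
\begin{gather*}
\tfrac23\big((2-y)\hat w+\tau\big)+\big(\tfrac23x+2y\big)p+\eta\zeta=0,\\
\tfrac23(y+2)^2\hat w-\tfrac1{18}\nu+x\big(\tfrac23(2-y)p-\eta\zeta\big)=0 .
\end{gather*}
After substituting \eqref{5.9} and \eqref{A.1}, each left side is a combination of $U$, $V$ and $1$ with coefficients depending only on $y$. In both equations all three coefficients vanish.

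At a critical point, a quadratic polynomial equals its constant term plus half of its linear term. Hence
\[
\cR=\tfrac16\tau^2+\frac{2y}{9(y+2)}-\tfrac1{18}\nu\hat w+\tfrac23x\tau p-\tfrac14x\eta\zeta .
\]
We substitute \eqref{5.9} and \eqref{A.1} once more. The coefficients of $U$ and $V$ are, respectively,
\begin{gather*}
\tfrac1{18}\nu+\tfrac43\tau(y+2)+\tfrac12(y+2)\big(y-\tfrac23\big)=\tfrac13\big(y+\tfrac23\big),\\
-\big(y+\tfrac43\big)\Big[\tfrac1{18}\nu+\tfrac43\tau(y+1)+\tfrac12y\big(y+\tfrac23\big)\Big]=-\tfrac23y\big(y+\tfrac43\big).
\end{gather*}
The remaining terms add up to
\[
-\tfrac12\tau^2+\frac1{y+2}\Big[\tfrac29y+\tfrac1{54}\nu+\tfrac29\tau(2-y)+\tfrac18y\big(y^2-\tfrac49\big)\Big]=-\tfrac12\tau^2+\tfrac18y^2-\tfrac1{12}y=\tfrac14\big(y-\tfrac89\big).
\]
This is \eqref{5.10}. \qed

\begin{thebibliography}{99}

\bibitem{AGS} E.~Abbena, S.~Garbiero and S.~Salamon, \emph{Bach-flat Lie groups in dimension 4}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013), 303--306.

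\bibitem{Bach} R.~Bach, \emph{Zur Weylschen Relativit\"atstheorie und der Weylschen Erweiterung des Kr\"ummungstensorbegriffs}, Math. Z. \textbf{9} (1921), 110--135.

\bibitem{Besse} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, Berlin, 1987.

\bibitem{BM} A.~Bhattacharya and S.~Maity, \emph{Stability of quadratic curvature functionals at product Einstein manifolds}, preprint.

\bibitem{Bon} J.~Bonifacio, \emph{Bootstrapping closed hyperbolic surfaces}, J. High Energy Phys. 2022, no.~3, 093.

\bibitem{BH} J.~Bonifacio and K.~Hinterbichler, \emph{Bootstrap bounds on closed Einstein manifolds}, J. High Energy Phys. 2020, no.~10, 069.

\bibitem{CERS} D.~Chouchkov, N.~M.~Ercolani, S.~Rayan and I.~M.~Sigal, \emph{Ginzburg--Landau equations on Riemann surfaces of higher genus}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{37} (2020), 79--103.

\bibitem{Der} A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

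\bibitem{ESZ} N.~M.~Ercolani, I.~M.~Sigal and J.~Zhang, \emph{Ginzburg--Landau equations on non-compact Riemann surfaces}, J. Funct. Anal. \textbf{285} (2023).

\bibitem{GJ} D.~Garbin and J.~Jorgenson, \emph{Spectral asymptotics on sequences of elliptically degenerating Riemann surfaces}, Enseign. Math. \textbf{64} (2018), 161--206.

\bibitem{GN} A.~R.~Gover and P.~Nurowski, \emph{Obstructions to conformally Einstein metrics in $n$ dimensions}, J. Geom. Phys. \textbf{56} (2006), 450--484.

\bibitem{GV1} M.~J.~Gursky and J.~A.~Viaclovsky, \emph{Rigidity and stability of Einstein metrics for quadratic curvature functionals}, J. Reine Angew. Math. \textbf{700} (2015), 37--91.

\bibitem{GV2} M.~J.~Gursky and J.~A.~Viaclovsky, \emph{Critical metrics on connected sums of Einstein four-manifolds}, Adv. Math. \textbf{292} (2016), 210--315.

\bibitem{Kob} O.~Kobayashi, \emph{On a conformally invariant functional of the space of Riemannian metrics}, J. Math. Soc. Japan \textbf{37} (1985), 373--389.

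\bibitem{KMP} P.~Kravchuk, D.~Maz\'a\v c and S.~Pal, \emph{Automorphic spectra and the conformal bootstrap}, Comm. Amer. Math. Soc. \textbf{4} (2024), 1--63.

\bibitem{LeBrun} C.~LeBrun, \emph{Bach-flat K\"ahler surfaces}, J. Geom. Anal. \textbf{30} (2020), 2491--2514.

\bibitem{Listing} M.~Listing, \emph{Conformal Einstein spaces in $N$-dimensions}, Ann. Global Anal. Geom. \textbf{20} (2001), 183--197.

\bibitem{LPPS} H.~L\"u, A.~Perkins, C.~N.~Pope and K.~S.~Stelle, \emph{Lichnerowicz modes and black hole families in Ricci quadratic gravity}, Phys. Rev. D \textbf{96} (2017), 046006.

\bibitem{Morrey} C.~B.~Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. \textbf{80} (1958), 198--218.

\bibitem{Taubes} C.~H.~Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. \textbf{36} (1992), 163--253.

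\end{thebibliography}

\end{document}
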